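\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Moving sums and Shepp's constants]
{Bosonic formulas for moving sums\\ and Shepp's constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that the Slepian process $W(t+1)-W(t)$ stays below a
level $h$ up to time $T$ decays exponentially in $T$. We determine the
exponent (Shepp's constant) and the prefactor for every $h$. They are limits
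of exact formulas for integer sequences with bounded moving sums. The same
formulas give the exponents of the Bernoulli and Poisson scan statistics and
the growth rate of the volumes of Stanley's polytopes.
\end{abstract}

\maketitle

\section{Introduction}
Let $W$ be a standard Brownian motion. The Slepian process
\[
S(t)=W(t+1)-W(t)\qquad(t\ge0)
\]
is the stationary Gaussian process with covariance $\max(1-|t-t'|,0)$.
For $h\in\R$ put
\[
F_T(h)=\PP\bigl(S(t)<h\ \text{ for all }0\le t\le T\bigr),\qquad
\Lambda(h)=-\lim_{T\to\infty}\frac1T\log F_T(h).
\]

Slepian \cite{Sl} computed $F_T(h)$ for $T\le1$. In 1971 Shepp \cite{Sh}
expressed it for all $T$ as a multiple integral of a determinant. The dimension
of the integral and the size of the determinant grow with $T$, and he left
open the behavior for large $T$. Noonan and Zhigljavsky \cite{NZ} named the
numbers $\Lambda(h)$ Shepp's constants and gave accurate approximations, such
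as $\Lambda(0)\approx1.5972$. As far as we know, no exact value has been found
for any $h$. The number $\Lambda(0)$ is the persistence exponent of $S$. Such
exponents are known exactly for very few stationary Gaussian processes that
are not Markov, see \cite{AS,BMS}.

In this paper we solve Shepp's problem. For real $\nu$ define
\begin{equation}\label{H}
H(\nu)=\sqrt{2\max(-\nu,0)}
-\frac1{2\pi}\int_{-\infty}^{\infty}\log\bigl|1-e^{\nu-\xi^2/2}\bigr|\,d\xi .
\end{equation}
We prove that $H$ is a decreasing real analytic bijection of $\R$ and that
\[
\Lambda(h)=\frac{h^2}2+H^{-1}(h).
\]
We also find the limit of $e^{\Lambda(h)T}F_T(h)$ (Theorem \ref{thm:shepp}).

Shepp's determinant plays no role in our approach. We replace $S$ by the moving
sums of a sequence of non-negative integers, subject to
\begin{equation}\label{KL}
x_i+\dots+x_{i+l-1}\le k .
\end{equation}
We find the exponential growth of the weighted number of such sequences for
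all $k$ and $l$, and then let $k,l\to\infty$.

The method is taken from Feigin, Jimbo, Loktev, Miwa and Mukhin \cite{FJLMM},
who studied the $q$-characters of the sequences \eqref{KL}. Adding one entry to
a sequence is a summation over a segment. Applied to an exponential function
of the boundary data, it gives two terms $A$ and $B$, one for each end of the
segment. They showed that most of the terms produced by iteration cancel in
pairs, which leaves a bosonic formula, that is, an alternating sum of
exponentials. We need the case $q=1$, where their series are singular. There we
find a finite alternating sum in which all the $A$-terms cancel in pairs while
the $B$-terms are permuted. This sum is the leading eigenvector of the
recursion.

The eigenvector has the form of a Bethe ansatz, and the later steps owe much to
work on the totally asymmetric exclusion process on a ring. Bethe equations that
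reduce to a single polynomial appear in \cite{GS}, the function $\Li_{3/2}$ in
\cite{DL}, and prefactors given by the exponential of the integral of a square
in \cite{Pr,BL}. Lemma \ref{lem:cauchy} is a form of an identity from
\cite{MS}. Treating persistence exponents as eigenvalues of compact operators,
as in Section \ref{ss:comp}, is standard, see \cite{AMZ}.

Section \ref{sec:2} introduces the recursion and the operators $A,B$, and states
the results. The cancellation is carried out in Section \ref{sec:3}, and the
prefactor is computed in Section \ref{sec:4}. In Section \ref{sec:5} we pass to
the Slepian process. Section \ref{sec:6} treats scan statistics and volumes of
polytopes.

\section{The $(k,l)$--configurations and their growth}\label{sec:2}

\subsection{The $(k,l)$--configurations}
Fix integers $k\ge1$, $l\ge2$. A {\em configuration of length $N$} is a sequence
$x=(x_1,\dots,x_N)$ of non-negative integers in which any $l$ or fewer
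consecutive entries have sum at most $k$. For $z>0$ let
\[
Z_N(z)=\sum_x z^{|x|},\qquad |x|=x_1+\dots+x_N,
\]
be the sum over these configurations. If $z<1$, then $P_N=(1-z)^NZ_N(z)$ is the
probability that $N$ independent geometric variables, with
$\PP(X=j)=(1-z)z^j$, form a configuration.

A {\em state} is a word $w=(w_1,\dots,w_{l-1})$ of non-negative integers with
$|w|\le k$. It records the last $l-1$ entries of a configuration. We also
describe it by the sums $c_j=w_j+\dots+w_{l-1}$, so that
\[
k\ge c_1\ge\dots\ge c_{l-1}\ge c_l=0 .
\]
Adding one entry defines a matrix $\cT=\cT(z)$ acting on functions of the state:
\begin{equation}\label{T}
(\cT f)(c_1,\dots,c_{l-1})=\sum_{x=0}^{k-c_1}z^x f(c_2+x,\dots,c_l+x).
\end{equation}
We have $Z_N(z)=(\cT^N\one)(0)$, where $\one$ is the constant function and $0$
is the zero state.

\begin{lem}\label{lem:PF}
There are positive real analytic functions $\rho(z)$, $\kappa(z)$ of $z>0$ with
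\[
Z_N(z)\sim\kappa(z)\rho(z)^N\qquad(N\to\infty).
\]
If $z<1$ and $\theta=(1-z)\rho(z)$, then
\begin{equation}\label{bounds}
\theta^N\le P_N\le\theta^{N-l+1}\quad(N\ge l),\qquad 1\le\kappa(z)\le\theta^{1-l}.
\end{equation}
\end{lem}
\begin{proof}
Every state leads to $0$, and is reached from $0$, in $l-1$ steps. So
$\cT^{2l-2}$ has positive entries. By the Perron--Frobenius theorem the
spectral radius $\rho$ is a simple and strictly dominant eigenvalue with
positive eigenvectors. It is therefore analytic in $z$, as is its spectral
projection. This gives the first assertion.

Independence gives $P_{pN}\le P_N^p$. A sequence of length $p(N-l+1)+l-1$ is
covered by $p$ blocks of length $N$, with consecutive blocks overlapping in
$l-1$ entries. It is a configuration if and only if each block is. These events
are decreasing, so Harris's inequality gives $P_{p(N-l+1)+l-1}\ge P_N^p$.
Taking $p$-th roots and letting $p\to\infty$, we get the bounds on $P_N$, and
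hence those on $\kappa$.
\end{proof}

\subsection{The operators $A$, $B$}
Let $u_1,\dots,u_l$ be complex numbers different from $1$ with
$u_1\cdots u_l=z$. Denote by $[u_1,\dots,u_l]$ the function
$c\mapsto\prod_{j=1}^lu_j^{k-c_j}$ of the state. To this symbol we attach the
two functions
\begin{align}
A[u_1,\dots,u_l]&=\frac{(u_{l-1}u_l)^k}{1-u_l}\prod_{j=1}^{l-2}u_j^{k-c_{j+1}},
\label{A}\\
B[u_1,\dots,u_l]&=-\frac{u_l^{k+1}}{1-u_l}\,[u_l,u_1,\dots,u_{l-1}].\label{B}
\end{align}
Up to a change of coordinates, $A$ and $B$ are the operators of
\cite[Section 2.2]{FJLMM} at $q=1$.

\begin{lem}\label{lem:AB}
We have $\cT[u_1,\dots,u_l]=A[u_1,\dots,u_l]+B[u_1,\dots,u_l]$.
\end{lem}
\begin{proof}
Since $z=u_1\cdots u_l$, the summand in \eqref{T} is
$u_l^{k+x}\prod_{j=1}^{l-1}u_j^{k-c_{j+1}}$. Now use $c_l=0$ and
\[
\sum_{x=0}^{k-c_1}u_l^x=\frac1{1-u_l}-\frac{u_l^{k-c_1+1}}{1-u_l}.\qedhere
\]
\end{proof}

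\subsection{The roots}
Put
\[
\varphi(u)=u^{k+1}(1-u)^{l-1},\qquad u_*=\frac{k+1}{k+l}.
\]
For $C>0$ list the $k+l$ roots of $\varphi(u)=C$, with multiplicity and in order
of decreasing modulus, as
\[
u_1,\dots,u_l,\ v_1,\dots,v_k .
\]
Let $D(u)=\prod_i(u-u_i)$ and $E(u)=\prod_j(u-v_j)$. Then
\begin{equation}\label{DE}
\varphi(u)-C=(-1)^{l-1}D(u)E(u).
\end{equation}

\begin{lem}\label{lem:gap}
For all $C>0$ we have $|u_l|>|v_1|$. The coefficients of $D$ and $E$ are real
analytic functions of $C$, and $u_1\cdots u_l>0$. For small $C$, the roots
$u_1,\dots,u_{l-1}$ are near $1$ and $u_l$ is the positive root near $0$.
\end{lem}
\begin{proof}
For a root $u$, the number $|1-u|$ is a strictly decreasing function of $|u|$.
Hence two roots of the same modulus are equal or conjugate. A multiple root
occurs only for $C=\varphi(u_*)$, and it is then the double root $u_*$.

For small $C$ there are $l-1$ roots near $1$ and $k+1$ roots near $0$. One of
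the latter, say $u_0$, is positive. Any other root $v$ near $0$ is not positive,
so $\varphi(u_0)=|\varphi(v)|>\varphi(|v|)$ and $|v|<u_0$. This proves the last
assertion, and the inequality $|u_l|>|v_1|$ for small $C$.

Suppose that the inequality fails for the first time at $C_0$. For $C<C_0$ the
polynomials $D,E$ are real, coprime and continuous in $C$. Let $D_0,E_0$ be
their limits along a sequence increasing to $C_0$. Some root of $D_0$ has the
same modulus as a root of $E_0$. Both polynomials are real, so they have a
common root. Thus $C_0=\varphi(u_*)$ and the common root is $u_*$. For $C<C_0$
there are two roots in $(0,1)$. They are roots of $D$ for small $C$, and hence
for all $C<C_0$. Both tend to $u_*$. So $u_*$ is a double root of $D_0$ and a
root of $E_0$, which is impossible.

Therefore $D$ and $E$ are real and coprime for all $C$, and so they depend
analytically on $C$. The product $u_1\cdots u_l$ is real, never zero, and
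positive for small $C$.
\end{proof}

We set
\[
M(C)=u_1\cdots u_l,\qquad \mu(t)=\log M(e^t),\qquad
R=\prod_{i=1}^l\prod_{j=1}^k(u_i-v_j).
\]
These are real analytic functions. A prime on $\mu$ or $R$ denotes the
derivative in $t=\log C$.

\subsection{Main result}
We first give the result for finite $k$ and $l$.

\begin{thm}\label{thm:disc}
The function $M$ is an increasing bijection of $(0,\infty)$. If $z=M(C)$, then
\begin{align}
\rho(z)&=\prod_{j=1}^k(1-v_j)=\Bigl(\frac{z^{k+1}}C\Bigr)^{1/(l-1)},\label{rho}\\
\kappa(z)&=\frac{z^{2k+1}}{C\,\mu'\,R}.\label{kappa}
\end{align}
\end{thm}

\begin{example}
Let $k=1$, $l=2$ and $C=(\sqrt5-1)/2$. Then $v_1=-C$, $z=1$, and $\rho=1+C$ is
the golden ratio. Here $Z_N(1)$ is a Fibonacci number.
\end{example}

The result for the Slepian process is the following.

\begin{thm}\label{thm:shepp}
The function $H$ defined in \eqref{H} is a real analytic bijection of $\R$ with
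$H'<0$. Let $h\in\R$ and $\nu=H^{-1}(h)$. There is $\delta=\delta(h)>0$ such
that
\[
F_T(h)=\mathcal K(h)\,e^{-\Lambda(h)(T+1)}\bigl(1+O(e^{-\delta T})\bigr)
\qquad(T\to\infty),
\]
where
\[
\Lambda(h)=\nu+\frac{h^2}2,\qquad
\mathcal K(h)=\exp\int_{-\infty}^{\nu}
\Bigl(H'(s)^2-\frac{H''(s)}{H'(s)}\Bigr)ds .
\]
\end{thm}

The proof of Theorem \ref{thm:disc} occupies Sections \ref{sec:3} and
\ref{sec:4}. Theorem \ref{thm:shepp} is deduced from it in Section \ref{sec:5}.

Let $\Li_{3/2}(y)=\sum_{p\ge1}p^{-3/2}y^p$. Expanding the logarithm in \eqref{H}
gives
\begin{equation}\label{Hneg}
H(\nu)=\sqrt{-2\nu}+\frac{\Li_{3/2}(e^\nu)}{\sqrt{2\pi}}\qquad(\nu<0).
\end{equation}
For $-2\pi<\nu<0$ there is the classical expansion
$\Li_{3/2}(e^\nu)=-2\sqrt{-\pi\nu}+\sum_{j\ge0}\zeta(\frac32-j)\nu^j/j!$, see
\cite[Section 1.11]{Er}. Since $H$ is analytic, it follows that
\[
H(\nu)=\frac1{\sqrt{2\pi}}\sum_{j\ge0}\zeta\Bigl(\frac32-j\Bigr)\frac{\nu^j}{j!}
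\qquad(|\nu|<2\pi).
\]

\begin{example}
The persistence exponent $\Lambda(0)=1.5972\dots$ of the Slepian process is the
unique root in $(-2\pi,2\pi)$ of
\[
\sum_{j\ge0}\zeta\Bigl(\frac32-j\Bigr)\frac{\nu^j}{j!}=0 .
\]
This agrees with the numerical value in \cite{NZ}. One also finds
$\mathcal K(0)\approx2.19$, $\Lambda(1)\approx0.5720$ and
$\Lambda(2)\approx0.1279$.
\end{example}

\begin{example}
At the level $h=\zeta(3/2)/\sqrt{2\pi}$ we have $\nu=0$, so
$\Lambda(h)=\zeta(3/2)^2/(4\pi)$.
\end{example}

\section{Cancellation pairs}\label{sec:3}
In this section and the next, $z=M(C)$. Unless we say otherwise, $C$ is small,
so that all the roots are simple.

\subsection{The eigenvector}
Consider the alternating sum
\begin{equation}\label{f}
f=\sum_{\sigma\in\mathfrak S_l}\sgn(\sigma)\,a_\sigma\,
[u_{\sigma(1)},\dots,u_{\sigma(l)}],\qquad
a_\sigma=\prod_{j=1}^l(1-u_{\sigma(j)})^{j-1}.
\end{equation}
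Its value at a state is
$f(c)=\det\bigl[(1-u_i)^{j-1}u_i^{k-c_j}\bigr]_{i,j=1}^l$. In particular
$f(0)=z^k\prod_{i<j}(u_i-u_j)\ne0$.

\begin{prop}\label{prop:eig}
We have $\cT f=E(1)f$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:AB} to each term of \eqref{f}.

Pair $\sigma$ with the permutation obtained by exchanging $\sigma(l-1)$ and
$\sigma(l)$. By \eqref{A}, the function
$a_\sigma A[u_{\sigma(1)},\dots,u_{\sigma(l)}]$ depends on the last two roots
only through the factor
\[
(1-u_{\sigma(l-1)})^{l-2}(1-u_{\sigma(l)})^{l-2}
(u_{\sigma(l-1)}u_{\sigma(l)})^k ,
\]
which is symmetric in them. The two members of a pair have opposite signs, so
all the $A$-terms cancel.

Let $\tau=(\sigma(l),\sigma(1),\dots,\sigma(l-1))$. Then
$\sgn\tau=(-1)^{l-1}\sgn\sigma$ and
$a_\tau=a_\sigma D(1)(1-u_{\sigma(l)})^{-l}$. By \eqref{B},
\[
a_\sigma B[u_{\sigma(1)},\dots,u_{\sigma(l)}]
=-\frac{\varphi(u_{\sigma(l)})}{D(1)}\,a_\tau\,[u_{\tau(1)},\dots,u_{\tau(l)}].
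\]
Since $\varphi(u_{\sigma(l)})=C$, the $B$-terms add up to $(-1)^lCf/D(1)$.
By \eqref{DE} at $u=1$ we have $(-1)^lC/D(1)=E(1)$.
\end{proof}

\subsection{The leading eigenvalue}\label{ss:lead}
At $z=0$ we have $\cT^{l-1}g=g(0)\one$ for every function $g$. So $\cT(0)$ has
the simple eigenvalue $1$, and its other eigenvalues vanish. Hence for small $z$
the only eigenvalue of $\cT(z)$ of modulus greater than $1/2$ is $\rho(z)$.

As $C\to0$ we have $M(C)\to0$ and $E(1)\to1$. Thus $\rho(M(C))=E(1)$ for small
$C$. Both sides are real analytic on $(0,\infty)$, so this holds for all $C>0$.

Multiplying the equations $\varphi(u_i)=C$ gives
$C^l=z^{k+1}D(1)^{l-1}$. With $D(1)=(-1)^lC/\rho(z)$ this becomes
\begin{equation}\label{inv}
C=z^{k+1}\rho(z)^{1-l},
\end{equation}
which proves \eqref{rho}. By \eqref{inv}, $C$ is determined by $z=M(C)$, so $M$
is injective. It is continuous and tends to $0$ as $C\to0$. It tends to $\infty$
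as $C\to\infty$, because all the roots do. So $M$ is an increasing bijection.

\section{Proof of the formula for $\kappa$}\label{sec:4}

\subsection{The left eigenvector}
Let $w^*$ denote the word $w$ read backwards. The entries of $\cT$ satisfy
\[
z^{|w|}\,\cT(w,\tilde w)=z^{|\tilde w|}\,\cT(\tilde w^*,w^*).
\]
Indeed, both sides vanish unless $w$ and $\tilde w$ are the beginning and the end
of a word $y$ of length $l$ with $|y|\le k$, and in that case both equal
$z^{|y|}$. Hence $w\mapsto z^{|w|}f(w^*)$ is a left eigenvector with eigenvalue
$\rho$.

The sums attached to $w^*$ are $c_1-c_{l+1-j}$. Reversing the columns of the
determinant $f(w^*)$, we find
\[
z^{|w|}f(w^*)=(-1)^{l(l-1)/2}z^k\,g(c),\qquad
g(c)=\det\bigl[(1-u_i)^{l-j}u_i^{c_j}\bigr]_{i,j=1}^l .
\]
Moreover
\[
\sum_wz^{|w|}f(w^*)=\sum_wz^{|w|}f(w)=(\cT^{l-1}f)(0)=\rho^{l-1}f(0),
\]
so $\sum_cg(c)=\rho^{l-1}g(0)$. The spectral projection of $\one$ is
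$f\cdot\sum_c g(c)/\sum_c f(c)g(c)$. Evaluating it at $0$, we obtain
\begin{equation}\label{kap1}
\kappa=\frac{\rho^{l-1}f(0)g(0)}{\sum_cf(c)g(c)},\qquad
f(0)g(0)=z^k\prod_{i\ne j}(u_i-u_j)=z^k\prod_{i=1}^lD'(u_i).
\end{equation}

\subsection{A summation formula}
The next lemma is the Cauchy identity for Grothendieck polynomials of Motegi and
Sakai \cite{MS}, in our variables. We include a proof. Write $\varphi_{k,l}$ for
$\varphi$, and put
\[
J_{k,l}(a,b)=\frac{\varphi_{k,l}(a)-\varphi_{k,l}(b)}{a-b}.
\]

\begin{lem}\label{lem:cauchy}
Let $k\ge-1$, $l\ge1$, and let $a_1,\dots,a_l,b_1,\dots,b_l$ be indeterminates.
Then
\[
\sum_{k\ge c_1\ge\dots\ge c_l\ge0}
\det\bigl[(1-a_i)^{j-1}a_i^{k-c_j}\bigr]\,
\det\bigl[(1-b_i)^{l-j}b_i^{c_j}\bigr]
=\det\bigl[J_{k,l}(a_i,b_j)\bigr].
\]
\end{lem}
\begin{proof}
For $l=1$ this is a geometric sum. For $k=-1$ the sum is empty, and the right
side vanishes because $J_{-1,l}$ has degree at most $l-2$ in $a$. For $k\ge0$,
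$l\ge2$ we use induction on $k+l$. Put
\[
X=\bigl[a_iJ_{k-1,l}(a_i,b_j)\bigr],\qquad
Y=\bigl[(1-a_i)J_{k,l-1}(a_i,b_j)\bigr],\qquad
\psi_j=\varphi_{k-1,l}(b_j).
\]
The terms with $c_1<k$ sum to $\det X$.

In a term with $c_1=k$, the first columns of the two determinants are
$e=(1,\dots,1)^t$ and $\psi$. Expand along these columns and apply the case
$(k,l-1)$. The sum of these terms becomes
\[
L(Y):=\sum_{i,j}\psi_j\operatorname{cof}_{ij}(Y)
=-\det\begin{pmatrix}Y&e\\ \psi^t&0\end{pmatrix}.
\]
Column operations show that $L(Y)$ does not change when a matrix with equal rows
is added to $Y$. The identities
\[
J_{k,l}(a,b)=aJ_{k-1,l}(a,b)+\varphi_{k-1,l}(b)
=(1-a)J_{k,l-1}(a,b)-\varphi_{k,l-1}(b)
\]
show that $X-Y$ is such a matrix. So the whole sum equals
\[
\det X+L(X)=\det(X+e\psi^t)=\det\bigl[J_{k,l}(a_i,b_j)\bigr].\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:disc}}
After Section \ref{ss:lead}, only \eqref{kappa} remains. In Lemma
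\ref{lem:cauchy}, the terms with $c_l\ge1$ sum to
$b_1\cdots b_l\det[J_{k-1,l}(a_i,b_j)]$. The states correspond to the terms with
$c_l=0$. Setting $a_i=b_i=u_i$, we get
\[
\sum_cf(c)g(c)=\det\bigl[J_{k,l}(u_i,u_j)\bigr]
-z\det\bigl[J_{k-1,l}(u_i,u_j)\bigr].
\]
Since $\varphi(u_i)=C$ and $\varphi_{k-1,l}(u)=\varphi(u)/u$,
\[
J_{k,l}(u_i,u_j)=\delta_{ij}\varphi'(u_i),\qquad
J_{k-1,l}(u_i,u_j)=\delta_{ij}\frac{\varphi'(u_i)}{u_i}-\frac C{u_iu_j}.
\]
The second matrix is a diagonal matrix plus a matrix of rank one. Hence
\[
\sum_cf(c)g(c)=\prod_{i=1}^l\varphi'(u_i)\cdot\sum_{i=1}^l\frac C{u_i\varphi'(u_i)}
=\mu'\prod_{i=1}^l\varphi'(u_i),
\]
where we used $du_i/dt=C/\varphi'(u_i)$. By \eqref{DE} we have
$\prod_i\varphi'(u_i)=R\prod_iD'(u_i)$. Now \eqref{kap1} and \eqref{inv} give
\[
\kappa\,\mu'R=\rho^{l-1}z^k=z^{2k+1}/C
\]
for small $C$. By analyticity this holds for all $C>0$. In particular $\mu'R$
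never vanishes, and \eqref{kappa} follows.\qed

\subsection{A differential equation}
The product $R$ can be eliminated from \eqref{kappa}. Regard $\kappa$ as a
function of $t$.

\begin{prop}\label{prop:ode}
For all $t\in\R$,
\[
\frac d{dt}\log(\kappa\mu')
=\frac{\bigl(1-(k+1)\mu'\bigr)\bigl(1-(k+l)\mu'\bigr)}{l-1}.
\]
\end{prop}
\begin{proof}
By analyticity we may again take $C$ small. Each root $u$ satisfies
\[
(k+l)\frac{du}{dt}=(k+l)\frac{\varphi(u)}{\varphi'(u)}
=\frac{u(1-u)}{u_*-u}=u+u_*-1+\frac{u_*(1-u_*)}{u_*-u}.
\]
Put $s=\sum_i(u_*-u_i)^{-1}$. Since $\varphi'(u_*)=0$, the logarithmic
derivative of \eqref{DE} at $u_*$ gives $\sum_j(u_*-v_j)^{-1}=-s$. Therefore
\[
(k+l)\mu'=l+(1-u_*)s,\qquad (k+l)\frac{R'}R=kl-u_*(1-u_*)s^2 .
\]
Eliminating $s$, with $u_*/(1-u_*)=(k+1)/(l-1)$, we find
\[
(l-1)\frac{R'}R=-l+2(k+1)l\,\mu'-(k+1)(k+l)\mu'^2 .
\]
By \eqref{kappa} the required derivative is $(2k+1)\mu'-1-R'/R$, and the
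assertion follows.
\end{proof}

\section{The Slepian process}\label{sec:5}
In this section
\[
k=n-1,\qquad l=n+1,\qquad \varphi(u)=\bigl(u(1-u)\bigr)^n,
\]
and $n\to\infty$.

\subsection{Exchanging the limits}\label{ss:comp}
We use Jentzsch's theorem \cite[Theorem V.6.6]{Sch} in the following form.
Suppose that an integral operator on $L^2$ of a finite measure space has a
bounded kernel which is positive almost everywhere. Then its spectral radius is
positive,is an algebraically simple eigenvalue, and exceeds the modulus of every other
point of the spectrum. The corresponding eigenfunctions of the operator and of
its adjoint are positive almost everywhere.

\begin{prop}\label{prop:lim}
Let $h\in\R$, and let $z_n\in(0,1)$ satisfy $\sqrt{2n}\,(1-2z_n)\to h$. Put
$\theta_n=(1-z_n)\rho(z_n)$ and $\kappa_n=\kappa(z_n)$. Then the limits
$r=\lim\theta_n^n$ and $\mathcal K=\lim\kappa_n$ exist and are positive, and for
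some $\delta>0$
\[
F_T(h)=\mathcal K\,r^{T+1}\bigl(1+O(e^{-\delta T})\bigr).
\]
\end{prop}
\begin{proof}
Let $X_1,\dots,X_n$ be independent geometric variables with parameter $z_n$. Let
$W_n$ be the piecewise linear function on $[0,1]$ with
\[
W_n(i/n)=(2n)^{-1/2}\sum_{j\le i}(X_j-\EE X_j).
\]
The variance of $X_1$ tends to $2$ and its fourth moment is bounded. So $W_n$
converges in law to Brownian motion on $[0,1]$, by the invariance principle for
triangular arrays. By Skorokhod's theorem we may assume that all the $W_n$ and a
Brownian motion $W$ are defined on one probability space $\Omega$, and that
$W_n\to W$ uniformly almost surely. Since $\EE X_1=z_n/(1-z_n)$,
\[
h_n:=\frac{k-l\,\EE X_1}{\sqrt{2n}}\longrightarrow h .
\]

For $\tau\in[0,1]$ let $j_n=\lfloor\tau(n-1)\rfloor+1$. Define kernels on
$\Omega\times\Omega$ as the indicator functions of the following events, where a
tilde refers to the second variable:
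\begin{align*}
G_\tau&:\quad W(1)-W(t)+\widetilde W(t)<h\quad\text{for }0\le t\le\tau,\\
G_{n,\tau}&:\quad W_n(1)-W_n\bigl(\tfrac in\bigr)
+\widetilde W_n\bigl(\tfrac{i+1}n\bigr)\le h_n\quad\text{for }0\le i<j_n .
\end{align*}
We use the same letters for the operators on $L^2(\Omega)$, and write $K=G_1$,
$K_n=G_{n,1}$. Cut time into blocks of length $1$, and a sequence into blocks of
length $n$. Each window of $l=n+1$ entries meets exactly two blocks. Thus for
every integer $p\ge0$,
\begin{equation}\label{blocks}
F_{p+\tau}(h)=\langle\one,K^pG_\tau\one\rangle,\qquad
P_{(p+1)n+j_n}=\langle\one,K_n^pG_{n,\tau}\one\rangle .
\end{equation}

The law of $\max_{[0,\tau]}S$ has no atom. Indeed, adding a constant drift to
the Brownian motion on $[0,2]$ shifts $S$ by that constant and gives an
equivalent measure, so one atom would produce uncountably many. Hence
$G_{n,\tau}\to G_\tau$ almost everywhere, and therefore in the Hilbert--Schmidt
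norm.

The kernel $K$ vanishes outside $\Omega_0\times\Omega_0$, where
$\Omega_0=\{W(1)<h\}$. On $\Omega_0\times\Omega_0$ the kernel of $K^2$ is the
Wiener measure of the open set of paths $y$ such that
\[
W(1)-W(t)+y(t)<h,\qquad y(1)-y(t)+\widetilde W(t)<h\qquad(0\le t\le1).
\]
This set is not empty. For small $\varepsilon$ and large $b$ it contains the
piecewise linear path with values $0,-b,-b,-2b$ at
$0,\varepsilon,1-\varepsilon,1$. So Jentzsch's theorem applies to $K^2$ on
$L^2(\Omega_0)$. Since $K$ has a non-negative kernel and commutes with $K^2$, it
has a simple eigenvalue $r>0$, and the rest of its spectrum lies in a disc
$|\lambda|<r_0$ with $r_0<r$. The spectral projection $\Pi$ for $r$ has a
positive kernel on $\Omega_0\times\Omega_0$. We have $K\le G_\tau\le1$, so
uniformly in $\tau$
\begin{equation}\label{spec}
F_{p+\tau}(h)=a(\tau)r^p+O(r_0^p),\qquad
a(\tau)=\langle\one,\Pi G_\tau\one\rangle\ge r\langle\one,\Pi\one\rangle>0 .
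\end{equation}

Fix $\tau$. Since $K_n\to K$ in norm, for large $n$ the operator $K_n$ has one
simple eigenvalue $r_n$ outside the disc $|\lambda|<r_0$ and no other spectrum
there. Moreover $r_n\to r$, and the spectral projections converge to $\Pi$. By
\eqref{blocks},
\[
P_{(p+1)n+j_n}\sim a_n(\tau)\,r_n^p\quad(p\to\infty),
\qquad\text{where }a_n(\tau)\to a(\tau).
\]
Comparison with $P_N\sim\kappa_n\theta_n^N$ gives $r_n=\theta_n^n$ and
$a_n(\tau)=\kappa_n\theta_n^{n+j_n}$. Hence $\theta_n^n\to r$, the sequence
$\kappa_n$ has a positive limit $\mathcal K$, and $a(\tau)=\mathcal Kr^{1+\tau}$.
It remains to substitute this in \eqref{spec}.
\end{proof}

\subsection{The function $H$}
Put $C=4^{-n}e^\nu$, and define $H_n(\nu)$ by
\begin{equation}\label{Hn}
M(C)=\frac12\exp\Bigl(-\frac{H_n(\nu)}{\sqrt{2n}}\Bigr).
\end{equation}

\begin{lem}\label{lem:H}
The functions $H_n$ and $H$ extend holomorphically to the strip
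$|\operatorname{Im}\nu|<\pi$, and $H_n\to H$ locally uniformly there.
\end{lem}
\begin{proof}
The roots of $\varphi(u)=C$ are $(1\pm y_j)/2$, where
\[
y_j=\sqrt{1-e^{s_j}},\qquad s_j=\frac{\nu+2\pi ij}n,\qquad -\frac n2<j\le\frac n2,
\]
and we take principal branches. By Lemma \ref{lem:gap}, for small $C$ the roots
$u_1,\dots,u_l$ are the $n$ numbers $(1+y_j)/2$ together with $(1-y_0)/2$. Hence
\begin{equation}\label{logM}
\log M(C)=\frac\nu n-2\log2+\sum_{j\ne0}\log\frac{1+y_j}2 .
\end{equation}
The right side is holomorphic in the strip, and the left side is real analytic.
So \eqref{logM} holds for all real $\nu$, and it gives the extension of $H_n$.

Let $\nu<0$. From the series
$\log\frac{1+\sqrt{1-x}}2=-\sum_{m\ge1}\frac1{2m}\binom{2m}m4^{-m}x^m$ we get
\[
H_n(\nu)=-\sqrt{2n}\,\log\Bigl(1-\sqrt{1-e^{\nu/n}}\Bigr)
+\sqrt{2n}\sum_{p\ge1}\binom{2np}{np}4^{-np}\,\frac{e^{p\nu}}{2p}.
\]
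The number $\binom{2m}m4^{-m}$ is at most $(\pi m)^{-1/2}$ and is asymptotic to
it. So $H_n(\nu)$ tends to the right side of \eqref{Hneg}.

Differentiating \eqref{logM} twice gives
\[
H_n''(\nu)=(2n)^{-3/2}\sum_{j\ne0}e^{s_j}(1-e^{s_j})^{-3/2}.
\]
In the strip we have $\pi|j|/n\le|\operatorname{Im}s_j|\le3\pi/2$. On a compact
subset, therefore, $e^{s_j}$ is bounded and $|1-e^{s_j}|$ is at least a positive
constant times $|j|/n$. So $H_n''$ is locally bounded, uniformly in $n$. Since
$H_n(-1)$ and $H_n(-2)$ converge, $H_n$ is locally bounded too. By Vitali's
theorem $H_n$ converges locally uniformly to a holomorphic function
$\widehat H$. It is real on $\R$ and equals $H$ on the negative axis.

By analytic continuation from $\operatorname{Re}\nu<0$,
\[
\widehat H(\nu)=\sqrt{-2\nu}
-\frac1{2\pi}\int_{-\infty}^\infty\log\bigl(1-e^{\nu-\xi^2/2}\bigr)d\xi
\qquad(0<\operatorname{Im}\nu<\pi).
\]
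Take real parts and let $\operatorname{Im}\nu$ decrease to $0$. The real part of
the integrand then decreases, and monotone convergence gives $\widehat H=H$ on
$\R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shepp}}
Fix $\nu\in\R$ and put $h=H(\nu)$, $z_n=M(4^{-n}e^\nu)$. By \eqref{Hn} and Lemma
\ref{lem:H} we have $\sqrt{2n}\,(1-2z_n)\to h$. So Proposition \ref{prop:lim}
applies. By \eqref{rho},
\[
\theta_n^n=\bigl(4z_n(1-z_n)\bigr)^ne^{-\nu}
=\bigl(1-(1-2z_n)^2\bigr)^ne^{-\nu}\longrightarrow e^{-h^2/2-\nu}.
\]
This proves
\begin{equation}\label{Lam}
\Lambda(H(\nu))=\nu+\tfrac12H(\nu)^2 .
\end{equation}

Write $\kappa_n(\nu)=\kappa(z_n)$, and let $\kappa_\infty(\nu)>0$ be its limit.
Here $\mu'=-H_n'/\sqrt{2n}$, so Proposition \ref{prop:ode} gives, for any
$\nu_0\in\R$,
\[
\kappa_n(\nu)H_n'(\nu)=\kappa_n(\nu_0)H_n'(\nu_0)
\exp\int_{\nu_0}^\nu\Bigl(H_n'(s)^2+\frac{3H_n'(s)}{\sqrt{2n}}+\frac1n\Bigr)ds .
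\]
By Lemma \ref{lem:H} we may pass to the limit:
\begin{equation}\label{Klim}
\kappa_\infty(\nu)H'(\nu)=\kappa_\infty(\nu_0)H'(\nu_0)
\exp\int_{\nu_0}^\nu H'(s)^2\,ds .
\end{equation}

By \eqref{Hneg}, as $s\to-\infty$ the function $H(s)-\sqrt{-2s}$ and its first
two derivatives are $O(e^s)$. This has three consequences. First, $H'(\nu_0)<0$
for $\nu_0$ near $-\infty$, so \eqref{Klim} shows that $H'<0$ everywhere. Second,
$H'(s)^2-H''(s)/H'(s)=O(|s|^{1/2}e^s)$, which is integrable at $-\infty$. Third,
by \eqref{Lam} we have $\Lambda(H(\nu_0))\to0$ as $\nu_0\to-\infty$.

The bounds \eqref{bounds} give
$1\le\kappa_\infty(\nu_0)\le e^{\Lambda(H(\nu_0))}$, and hence
$\kappa_\infty(\nu_0)\to1$. We can write \eqref{Klim} as
\[
\kappa_\infty(\nu)=\kappa_\infty(\nu_0)
\exp\int_{\nu_0}^\nu\Bigl(H'(s)^2-\frac{H''(s)}{H'(s)}\Bigr)ds .
\]
Letting $\nu_0\to-\infty$, we obtain the formula for $\mathcal K(h)$.

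It remains to see that $H$ is onto. It tends to $+\infty$ as $\nu\to-\infty$.
Suppose that $H\ge h_0$ on $\R$. The function $\Lambda$ is non-increasing, and it
is finite by Proposition \ref{prop:lim}. So \eqref{Lam} gives
$\nu\le\Lambda(h_0)$ for every $\nu$, which is absurd.\qed

\section{Other moving sums}\label{sec:6}
Theorem \ref{thm:disc} also determines three other growth rates.

\subsection{Scan statistics}
For long intervals, the distributions of scan statistics are usually studied
through approximations and bounds \cite{Na,Ja,GNW}. We give their exact
exponential rates for Bernoulli trials and for the Poisson process.

\begin{cor}
Let $0<p<1$. Let $b_L$ be the probability that, among $L$ independent trials with
success probability $p$, no $k+l$ or fewer consecutive trials contain more than
$k$ successes. Then $b_L^{1/L}\to1/s$, where $s$ is the unique positive solution
of
\[
M\bigl(p^{k+1}(1-p)^{l-1}s^{k+l}\bigr)=ps .
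\]
\end{cor}
\begin{proof}
The limit exists because $b_{L+L'}\le b_Lb_{L'}$. If there are $N-1$ failures,
they cut the trials into $N$ runs of successes, possibly empty. The condition
says that the lengths of these runs form a configuration. Hence
\[
\sum_{L\ge0}b_Ls^L=\sum_{N\ge1}\bigl((1-p)s\bigr)^{N-1}Z_N(ps).
\]
This converges exactly when $(1-p)s\,\rho(ps)<1$. The left side of this
inequality increases continuously from $0$ to $\infty$. By \eqref{inv} it equals
$1$ if and only if the stated equation holds.
\end{proof}

\begin{cor}
Let $k\ge1$. For $c>0$ let $r_1\le r_2\le\cdots$ be the moduli of the roots of
$v^{k+1}e^{-v}=c$, counted with multiplicity. Then $\alpha=c/(r_1\cdots r_k)$ is
an increasing bijection of $(0,\infty)$ as a function of $c$. For a Poisson
process of rate $\alpha$, let $Q_T$ be the probability that no interval of
length $1$ in $[0,T]$ contains more than $k$ points. Then
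\[
\lambda^T\le Q_T\le\lambda^{T-1}\quad(T\ge1),\qquad
\lambda=\alpha^{k+1}e^{-\alpha}/c .
\]
\end{cor}
\begin{proof}
Take $C=c/l^{k+1}$ and $u=v/l$, and let $l\to\infty$. The equation
$\varphi(u)=C$ becomes $v^{k+1}(1-v/l)^{l-1}=c$. By Hurwitz's theorem the $k$
smallest moduli of its roots tend to $r_1,\dots,r_k$. By \eqref{DE} we have
$z=M(C)=C/|v_1\cdots v_k|$, so $lz\to\alpha$. By \eqref{rho} we get
$\theta^{l-1}=\varphi(z)/C\to\lambda$.

Place $X_i$ points at $i/l$, where the $X_i$ are geometric with parameter $z$.
This point process converges in law to the Poisson process of rate $\alpha$,
which almost surely has no two points at distance $1$. So
$P_{\lfloor lT\rfloor}\to Q_T$, and \eqref{bounds} gives the inequalities.

They show that $\alpha$ determines $\lambda$, and hence $c$. So the continuous
map $c\mapsto\alpha$ is injective. As $c\to0$ we have $r_j\sim c^{1/(k+1)}$ for
$j\le k$, and $\alpha\to0$. Finally, $Q_T\ge e^{-\alpha T}$ gives
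$c\le\alpha^{k+1}$, so $\alpha\to\infty$ as $c\to\infty$.
\end{proof}

\subsection{Stanley's polytopes}
Let $V_N$ be the volume of the polytope
\[
\{x\in\R_{\ge0}^N:\ x_i+\dots+x_{i+l-1}\le1\ \text{ for }1\le i\le N-l+1\}
\qquad(N\ge l).
\]
Stanley asked for these volumes \cite[Exercise 4.56]{St}. In \cite{AJR} the
numbers $N!\,V_N$ are shown to count certain cyclic orders.

\begin{cor}
For $c>0$ let $\beta(c)$ be the sum of the $l$ smallest real parts of the roots
of $s^{l-1}e^{-s}=c$, counted with multiplicity. There is a unique $c$ with
$\beta(c)=0$, and $V_N^{1/N}\to c^{-1/(l-1)}$.
\end{cor}
\begin{proof}
Write $\rho_k$ for $\rho$. Comparing lattice points with unit cubes gives
\[
k^NV_N\le Z_N(1)\le(k+l)^NV_N .
\]
Also $l^{-N}\le V_N\le1$. So $\gamma=\lim V_N^{1/N}$ exists and is positive, and
$\rho_k(1)/k\to\gamma$ as $k\to\infty$.

Let $c_k\to c>0$, and take $C=c_k/k^{l-1}$, $u=1-s/k$. The equation
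$\varphi(u)=C$ becomes $s^{l-1}(1-s/k)^{k+1}=c_k$, and $u_1,\dots,u_l$ correspond
to the $l$ roots $s$ of smallest modulus. For the roots of the limiting equation,
$\operatorname{Re}s=(l-1)\log|s|-\log c$ increases with $|s|$. Hurwitz's theorem
therefore gives
\begin{equation}\label{beta}
M(c_k/k^{l-1})^{k+1}\longrightarrow e^{-\beta(c)} .
\end{equation}

First choose $c_k=(k/\rho_k(1))^{l-1}$. By \eqref{inv} the left side of
\eqref{beta} equals $1$, so $\beta(\gamma^{1-l})=0$.

Conversely, let $\beta(c)=0$, and take $c_k=c$ and $z_k=M(c/k^{l-1})$. Then
$k\log z_k\to0$. Every configuration satisfies $|x|\le k(N/l+1)$, so
$|\log\rho_k(z_k)-\log\rho_k(1)|\le k|\log z_k|/l\to0$. By \eqref{rho} we have
$(\rho_k(z_k)/k)^{l-1}\to1/c$, and hence $c=\gamma^{1-l}$.
\end{proof}

\begin{example}
For $l=2$ the two roots are $\pm\pi i/2$ and $c=\pi/2$. We recover the classical
growth rate $2/\pi$ of the Euler numbers divided by $N!$. For $l=3$ one finds
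$c\approx4.327$ and $\lim V_N^{1/N}\approx0.4808$.
\end{example}

\begin{thebibliography}{FJLMM}

\bibitem[AJR]{AJR} A.~Ayyer, M.~Josuat-Verg\`es and S.~Ramassamy,
Extensions of partial cyclic orders and consecutive coordinate polytopes,
{\it Ann. H. Lebesgue} {\bf 3} (2020), 275--297.

\bibitem[AMZ]{AMZ} F.~Aurzada, S.~Mukherjee and O.~Zeitouni,
Persistence exponents in Markov chains,
{\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 57} (2021), 1411--1441.

\bibitem[AS]{AS} F.~Aurzada and T.~Simon,
Persistence probabilities and exponents, in {\it L\'evy Matters V},
Lecture Notes in Math. {\bf 2149}, Springer, 2015.

\bibitem[BL]{BL} J.~Baik and Z.~Liu,
Fluctuations of TASEP on a ring in relaxation time scale,
{\it Comm. Pure Appl. Math.} {\bf 71} (2018), 747--813.

\bibitem[BMS]{BMS} A.~J.~Bray, S.~N.~Majumdar and G.~Schehr,
Persistence and first-passage properties in nonequilibrium systems,
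{\it Adv. Phys.} {\bf 62} (2013), 225--361.

\bibitem[DL]{DL} B.~Derrida and J.~L.~Lebowitz,
Exact large deviation function in the asymmetric exclusion process,
{\it Phys. Rev. Lett.} {\bf 80} (1998), 209--213.

\bibitem[Er]{Er} A.~Erd\'elyi, W.~Magnus, F.~Oberhettinger and F.~G.~Tricomi,
{\it Higher Transcendental Functions}, Vol.~I, McGraw-Hill, 1953.

\bibitem[FJLMM]{FJLMM} B.~Feigin, M.~Jimbo, S.~Loktev, T.~Miwa and E.~Mukhin,
Bosonic formulas for $(k,l)$--admissible partitions,
{\it Ramanujan J.} {\bf 7} (2003), 485--517.

\bibitem[GNW]{GNW} J.~Glaz, J.~Naus and S.~Wallenstein,
{\it Scan Statistics}, Springer, 2001.

\bibitem[GS]{GS} L.-H.~Gwa and H.~Spohn,
Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation,
{\it Phys. Rev. A} {\bf 46} (1992), 844--854.

\bibitem[Ja]{Ja} S.~Janson,
Bounds on the distributions of extremal values of a scanning process,
{\it Stochastic Process. Appl.} {\bf 18} (1984), 313--328.

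\bibitem[MS]{MS} K.~Motegi and K.~Sakai,
Vertex models, TASEP and Grothendieck polynomials,
{\it J. Phys. A} {\bf 46} (2013), 355201.

\bibitem[Na]{Na} J.~I.~Naus,
Approximations for distributions of scan statistics,
{\it J. Amer. Statist. Assoc.} {\bf 77} (1982), 177--183.

\bibitem[NZ]{NZ} J.~Noonan and A.~Zhigljavsky,
Approximating Shepp's constants for the Slepian process,
{\it Statist. Probab. Lett.} {\bf 153} (2019), 21--31.

\bibitem[Pr]{Pr} S.~Prolhac,
Finite-time fluctuations for the totally asymmetric exclusion process,
{\it Phys. Rev. Lett.} {\bf 116} (2016), 090601.

\bibitem[Sch]{Sch} H.~H.~Schaefer,
{\it Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem[Sh]{Sh} L.~A.~Shepp,
First passage time for a particular Gaussian process,
{\it Ann. Math. Statist.} {\bf 42} (1971), 946--951.

\bibitem[Sl]{Sl} D.~Slepian,
First passage time for a particular Gaussian process,
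{\it Ann. Math. Statist.} {\bf 32} (1961), 610--612.

\bibitem[St]{St} R.~P.~Stanley,
{\it Enumerative Combinatorics}, Vol.~1, second edition,
Cambridge University Press, 2012.

\end{thebibliography}

\end{document}
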